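\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand\R{{\mathbf{R}}}
\newcommand\Z{{\mathbf{Z}}}
\newcommand\Q{{\mathbf{Q}}}
\newcommand\F{{\mathcal{F}}}

\theoremstyle{plain}
  \newtheorem{theorem}{Theorem}
  \newtheorem{proposition}{Proposition}
  \newtheorem{lemma}{Lemma}
  \newtheorem{corollary}{Corollary}
\theoremstyle{remark}
  \newtheorem*{remark}{Remark}
  \newtheorem*{remarks}{Remarks}
  \newtheorem{example}{Example}

\begin{document}

\title[Small fractional parts of a polynomial]{The conjectured exponent for small fractional parts of a polynomial is false}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It has been conjectured that a real polynomial $f$ of degree $k$ with $f(0)=0$ satisfies $\min_{1\le n\le N}\|f(n)\|\ll N^{-1+\epsilon}$. We disprove this in every degree $k\ge2$: the exponent cannot exceed $1/2+1/(2k)$, even if the implied constant depends on $f$. We also prove a sharp form of Dirichlet's theorem for systems of polynomials with rational nonlinear coefficients, for which our examples are extremal.
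\end{abstract}

\maketitle

\section{Introduction}

Write $\|\cdot\|$ for the distance to $\Z$. For positive integers $k$ and $l$, let $\theta(k,l)$ be the supremum of the numbers $\theta$ for which
\begin{equation}\label{eq:problem}
\min_{1\le n\le N}\ \max_{1\le i\le l}\|f_i(n)\|\ll_{k,l,\theta}N^{-\theta}
\end{equation}
holds for all $N\geq 1$ and all $f_1,\dots,f_l\in\R[x]$ of degree at most $k$ which vanish at $0$. Dirichlet's theorem and the existence of badly approximable vectors give $\theta(1,l)=1/l$, so that $\theta(k,l)\le1/l$. The basic problem in the theory of \textit{small fractional parts of polynomials} is to find $\theta(k,l)$ for $k\ge2$.

For one polynomial this problem was taken up by Davenport \cite{davenport}, after work of Vinogradov and Heilbronn \cite{heilbronn} on monomials. Schmidt \cite{schmidt} (for $k=2$) and Baker \cite{baker82} proved that $\theta(k,1)\ge2^{1-k}$. For large $k$, Baker \cite{baker16} obtained $1/(2k(k-1))$ from Vinogradov's mean value theorem, and Hu \cite{hu} has recently obtained $1/(k(k-1))$. For monomials one has the better exponents $4/7$ when $k=2$, due to Zaharescu \cite{zaharescu}, and $1/(12.04k)$ when $k$ is large, due to Davidson \cite{davidson}, who builds on the work of Chow and Dietmann \cite{cd}. For systems, Maynard \cite{maynard} showed that $\theta(k,l)\gg_k1/l$, and Lau \cite{lau} improved the dependence on $k$. L\^e and Spencer \cite{ls1,ls2} established bounds of the shape \eqref{eq:problem} for intersective polynomials, and with $n$ restricted to the primes.

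The expectation has been that nonlinear terms cost nothing, that is, that $\theta(k,1)=1$ and more generally $\theta(k,l)=1/l$; see \cite{bakerbook} and the introduction of \cite{maynard}. This is what one would get if the values $f(n)$ behaved like independent random points. We know of no earlier upper bound for $\theta(k,1)$ smaller than $1$. Our main result shows that the conjecture fails in every nonlinear degree.

\begin{theorem}\label{th:main}
Let $k\ge2$. For every positive integer $N$ there is a polynomial $f\in\Q[x]$ of degree at most $k$, with $f(0)=0$, such that
\[
\|f(n)\|\ge\frac{\lfloor N^{1/k}\rfloor^{(k-1)/2}}{6N}\qquad\text{for all }1\le n\le N .
\]
Consequently
\[
\theta(k,1)\le\frac12+\frac1{2k}.
\]
\end{theorem}

\begin{example}
For every positive integer $d$, our construction gives
\[
\Big\|\frac{n^2}{d}+\frac n{d^2}\Big\|\ge\frac1{2d^{3/2}}\qquad(1\le n\le d^2/2).
\]
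Together with Schmidt's theorem, this yields $1/2\le\theta(2,1)\le3/4$.
\end{example}

\begin{example}
In the cubic case the bound $\theta(3,1)\le2/3$ comes from
\[
\Big\|\frac{2n^3}{d}+\frac{n^2}{d^2}+\frac n{d^3}\Big\|\ge\frac1{2d^{2}}\qquad(1\le n\le d^3/2).
\]
\end{example}

These polynomials vary with $N$, and one might hope to save the conjecture by allowing the implied constant to depend on $f$. That weaker statement is also false. In fact it is false for a typical polynomial in the sense of Baire category.

\begin{theorem}\label{th:generic}
Let $k\ge2$. The set of $(\alpha_1,\dots,\alpha_k)\in\R^k$ such that
\[
\min_{1\le n\le N}\|\alpha_1n+\cdots+\alpha_kn^k\|>\frac14N^{-\frac12-\frac1{2k}}
\]
for infinitely many positive integers $N$ is a dense $G_\delta$ set.
\end{theorem}

We next describe a sense in which Theorem \ref{th:main} is best possible. For a positive integer $r$, put
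\[
\F(k,r)=\Big\{\beta x+\frac{G(x)}r:\ \beta\in\R,\ G\in x^2\Z[x],\ \deg G\le k\Big\}.
\]
Thus the linear coefficient is arbitrary, and the other coefficients have common denominator $r$. Taking $n$ to be a multiple of $r$, one sees that Dirichlet's theorem holds for such polynomials with the loss of a factor $r$. The true loss turns out to be $\sqrt r$, up to a factor $r^\epsilon$, whatever the degree and the number of the polynomials. Below, $\omega(r)$ is the number of distinct prime factors of $r$.

\begin{theorem}\label{th:dirichlet}
Let $k\ge2$, $l\geq 1$ and $r\ge1$ be integers, let $N>0$, and let $\delta_1,\dots,\delta_l\in(0,1/2]$. Consider the inequalities
\begin{equation}\label{eq:system}
1\le n\le N,\qquad \|f_i(n)\|\le\delta_i\quad(i=1,\dots,l).
\end{equation}
\begin{enumerate}
\item There is a constant $C\geq 1$, depending only on $k$ and $l$, such that if
\[
N\delta_1\cdots\delta_l\ge C^{1+\omega(r)}\sqrt r,
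\]
then \eqref{eq:system} has an integer solution for all $f_1,\dots,f_l\in\F(k,r)$.
\item Suppose that $N\ge rs$ for some positive integer $s$ with $r\mid s^{k-1}$. $($This always holds if $N\ge r^2.)$ If
\[
N\delta_1\cdots\delta_l\le2^{-2l-1}\sqrt r,
\]
then there are $f_1,\dots,f_l\in\F(k,r)$ for which \eqref{eq:system} has no integer solution.
\end{enumerate}
\end{theorem}

For $0\le\sigma\le1$, define $\theta_\sigma(k,l)$ in the same way as $\theta(k,l)$, but require \eqref{eq:problem} only when $f_1,\dots,f_l\in\F(k,r)$ for some $r\le N^\sigma$.

\begin{corollary}\label{cor:exact}
Let $k\ge2$ and $l\ge1$. If $0\le\sigma\le1-1/k$, then
\[
\theta_\sigma(k,l)=\frac{2-\sigma}{2l}.
\]
Moreover $1/(2l)\le\theta_1(k,l)\le(k+1)/(2kl)$, so that $\theta_1(k,l)\to1/(2l)$ as $k\to\infty$.
\end{corollary}

We also obtain a limit for the exponents in the theorems of Maynard and of L\^e and Spencer.

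\begin{corollary}\label{cor:primes}
Let $k\ge2$ and $l\ge1$. Then $\theta(k,l)\le(k+1)/(2kl)$. Furthermore, let $h_j(x)=(x-1)^j$ for $j=1,\dots,k$; these polynomials satisfy the local condition of \cite[Theorem 4]{ls2}. If
\[
\min_{\substack{p\le N\\ p\ \mathrm{prime}}}\ \max_{1\le i\le l}\Big\|\sum_{j=1}^ka_{ij}h_j(p)\Big\|\ll N^{-\theta}
\]
uniformly in $N\ge2$ and in the real matrix $(a_{ij})$, then $\theta\le(k+1)/(2kl)$.
\end{corollary}

\begin{remarks} $ $
\begin{itemize}
\item The set in Theorem \ref{th:generic} has Lebesgue measure zero. Indeed, for random coefficients the values $f(n)$ are pairwise independent modulo $1$, so Chebyshev's inequality and the Borel--Cantelli lemma give the exponent $1-\epsilon$ almost surely.
\item The construction uses both the linear term and the condition $n\ge1$. It says nothing against the conjecture for monomials $\alpha n^k$, or against the variant of the problem in which $1\le|n|\le N$. It also leaves open whether $\|f(n)\|<n^{-1+\epsilon}$ always has infinitely many solutions.
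\item We do not determine $\theta(k,1)$. The value $1/2+1/(2k)$ is correct for $k=1$, and by Corollary \ref{cor:exact} it is correct for nonlinear denominators up to $N^{1-1/k}$. It is natural to ask whether it is always correct.
\end{itemize}
\end{remarks}

The idea behind Theorem \ref{th:main} is to choose the inverse function of $f$ rather than $f$ itself. The map $y\mapsto y-dy^2$ permutes the residue classes modulo $d^k$, and its inverse is a polynomial $F$ of degree at most $k$. If $F(n)$ is congruent to a small integer $y$, then $n$ is congruent to $y-dy^2$. But $y-dy^2$ is never positive, so it cannot be congruent to an element of $[1,d^k/2]$ until $dy^2$ has order $d^k$. A random model does not see this obstruction. It may be viewed as a $d$-adic relative of the familiar long gaps near rational points in the sequence $\sqrt n$ modulo $1$, whose gap distribution was found by Elkies and McMullen \cite{em}.

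Section \ref{sec:parabola} contains the construction. In Section \ref{sec:lemmas} we collect estimates for complete exponential sums and for sums over lattices. The first part of Theorem \ref{th:dirichlet} is proved in Section \ref{sec:simultaneous}. Theorems \ref{th:main} and \ref{th:generic} are proved in Section \ref{sec:1dim}, and the remaining statements on systems in Section \ref{sec:general}. The proof of Theorem \ref{th:main} uses nothing from Sections \ref{sec:lemmas} and \ref{sec:simultaneous}.

\medskip
\noindent\textbf{Notation.} Implied constants are allowed to depend on $k$, $l$ and $\epsilon$. We write $e(x)=e^{2\pi ix}$ and $\widehat\Phi(\xi)=\int\Phi(x)e(-\xi\cdot x)\,dx$, and $|\cdot|$ is the Euclidean norm. A \textit{lattice} is a discrete subgroup of a Euclidean space, of any rank. Its determinant is its covolume in its real span, and $\det\{0\}=1$.

\section{On the inverse of a parabola}\label{sec:parabola}

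\subsection{Definitions}
Fix $k\ge2$. Let $b,d,r$ be positive integers satisfying
\begin{equation}\label{eq:parameters}
b\le d,\qquad(b,d)=1,\qquad r\mid d^{k-1},
\end{equation}
and put $Q=dr$. Then $Q\mid d^k$, so there is an integer $\bar b$ with $b\bar b\equiv1\pmod Q$. Let
\[
c_j=\frac1j\binom{2j-2}{j-1}\qquad(j\geq1)
\]
be the Catalan numbers $1,1,2,5,\dots$, and define
\begin{equation}\label{eq:def}
F(x)=\sum_{j=1}^kc_j\,\bar b^{\,2j-1}d^{\,j-1}x^j,\qquad f_{b,d,r}(x)=\frac{F(x)}Q .
\end{equation}
The nonlinear coefficients of $F$ are multiples of $d$, so $f_{b,d,r}\in\F(k,r)$. The parameter $b$ is needed only for Theorem \ref{th:generic}. Elsewhere we take $b=\bar b=1$.

\subsection{Properties}
Inverses of quadratic permutation polynomials have been studied in coding theory (see, for example, \cite{lrs}). We need only the following instance of the reversion of a power series.

\begin{lemma}\label{lem:inverse}
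For every integer $n$ we have $bF(n)-dF(n)^2\equiv n\pmod Q$.
\end{lemma}

\begin{proof}
The formal series $c(z)=\sum_{j\ge1}c_jz^j$ satisfies $c(z)-c(z)^2=z$. Hence
\[
Y(x)=d^{-1}c(dx)=\sum_{j\ge1}c_jd^{\,j-1}x^j\in\Z[[x]]
\]
satisfies $Y-dY^2=x$. Since $Q\mid d^k$, the coefficients of $Y$ of degree greater than $k$ vanish modulo $Q$. The truncation $Y_k$ of $Y$ at degree $k$ therefore satisfies the polynomial congruence $Y_k-dY_k^2\equiv x\pmod Q$. As $F(x)\equiv bY_k(\bar b^2x)\pmod Q$, we obtain
\[
bF(x)-dF(x)^2\equiv b^2\big(Y_k(\bar b^2x)-dY_k(\bar b^2x)^2\big)\equiv b^2\bar b^2x\equiv x\pmod Q.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:gap}
Assume \eqref{eq:parameters}. Then
\[
\|f_{b,d,r}(n)\|\ge\frac{\sqrt r}{2Q}\qquad\text{for all }1\le n\le Q/2 .
\]
\end{proposition}

\begin{proof}
Choose an integer $y\equiv F(n)\pmod Q$ with $|y|=Q\|f_{b,d,r}(n)\|$. By Lemma \ref{lem:inverse}, the integer $n+dy^2-by$ is divisible by $Q$. Since $b\le d$ and $y$ is an integer, we have $|by|\le dy^2$. Thus $n+dy^2-by\geq n>0$, and it follows that
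\[
Q\le n+dy^2-by\le\frac Q2+2dy^2 .
\]
Hence $y^2\ge Q/(4d)=r/4$.
\end{proof}

\begin{example}
The same argument applies to the binomials $\alpha n^k+\beta n$ studied in \cite{baker16}, provided that $k$ is even. Let $1\le n\le d^2/2$, and suppose that $y\equiv n+dn^k\pmod{d^2}$. Then $y\equiv n\pmod d$, so $n+dy^k-y$ is a multiple of $d^2$. It is positive because $y^k\ge|y|$. Hence $2d|y|^k\ge d^2/2$, which gives
\[
\Big\|\frac{n^k}d+\frac n{d^2}\Big\|\ge\frac{(d/4)^{1/k}}{d^2}\qquad(1\le n\le d^2/2).
\]
So the exponent for these binomials is at most $1-1/(2k)$.
\end{example}

\section{Preparatory lemmas}\label{sec:lemmas}

We begin with the bounds of Hua and Weil for complete sums.

\begin{lemma}\label{lem:complete}
Let $\varphi\in x\Z[x]$ have degree at most $k$, let $u$ be a positive integer, and put $S=u^{-1}\sum_{x=1}^ue(\varphi(x)/u)$.
\begin{enumerate}
\item If no prime factor of $u$ divides all the coefficients of $\varphi$, then $S\ll u^{-1/k+\epsilon}$.
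\item Suppose that $u$ is squarefree and that its prime factors exceed $k$. Let $t$ be the product of the primes $p\mid u$ which do not divide all the coefficients of $\varphi$. Then $|S|\le(k-1)^{\omega(t)}t^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is \cite[Theorem 7.1]{vaughan}. In part (2), the Chinese remainder theorem expresses $S$ as the product over $p\mid u$ of the averages $p^{-1}\sum_{x=1}^pe(a_p\varphi(x)/p)$, where $p\nmid a_p$. Such an average equals $1$ if $p\nmid t$. If $p\mid t$, its modulus is at most $(k-1)p^{-1/2}$ by Weil's theorem \cite{weil}.
\end{proof}

The other lemmas are routine facts about lattices in $\R^D$, where $D=l+1$. Fix a smooth, radial, non-negative function $\psi\ne0$ supported in $|x|\le1/8$, and put $\Psi=\psi*\psi$. Then $\Psi$ is smooth, radial, non-negative and supported in $|x|\le1/4$. Also $\Psi(0)>0$, and $\widehat\Psi=\widehat\psi^{\,2}$ is non-negative and rapidly decreasing.

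\begin{lemma}\label{lem:lower}
For every lattice $\Lambda\subset\R^D$ we have $\sum_{\xi\in\Lambda}\widehat\Psi(\xi)\gg1/\det\Lambda$.
\end{lemma}

\begin{proof}
Let $W$ be the span of $\Lambda$. The restriction of $\widehat\Psi$ to $W$ is the Fourier transform on $W$ of the non-negative function $g(z)=\int_{W^\perp}\Psi(z+v)\,dv$, where $g=\Psi$ if $W=\R^D$. By Poisson summation in $W$, the sum is at least $g(0)/\det\Lambda$. The number $g(0)$ is positive and depends only on $\dim W$.
\end{proof}

\begin{lemma}\label{lem:count}
Let $\mu>0$, and let $\Lambda\subset\R^D$ be a lattice whose non-zero sublattices all have determinant at least $1/\mu$. Then, uniformly for $z\in\R^D$,
\[
\sum_{\xi\in\Lambda\setminus\{0\}}(1+|\xi|)^{-D-1}\ll\mu,\qquad
\sum_{\xi\in\Lambda}(1+|\xi+z|)^{-D-1}\ll1+\mu .
\]
\end{lemma}

\begin{proof}
We may assume that $\Lambda\ne\{0\}$. Let $\lambda_1\le\lambda_2\le\cdots$ be its successive minima. Hadamard's inequality and the hypothesis give $\lambda_1\cdots\lambda_i\ge1/\mu$ for each $i$. For $U\ge1$, the standard bound for the number of lattice points in terms of the minima (see \cite{bhw}) yields
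\[
\#\{\xi\in\Lambda:|\xi|\le U\}\ll\prod_i(1+U/\lambda_i)\ll1+U^D\mu .
\]
On taking differences, we get the same bound for a ball of radius $U$ with any centre. If the ball $|\xi|\le U$ contains a non-zero lattice point, then $1\le U/\lambda_1\le U\mu$. Hence this ball always contains $O(U^D\mu)$ non-zero lattice points. Both assertions follow by dyadic summation.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $\Lambda\subset\Lambda'$ be lattices in $\R^D$ such that $\Lambda=\Lambda'\cap W$, where $W$ is the span of $\Lambda$. Let $X,Y>0$. Suppose that every sublattice of $\Lambda$, including $\{0\}$, has determinant at least $X^{-1}\det\Lambda$, and that every lattice $\Lambda''$ with $\Lambda\subsetneq\Lambda''\subset\Lambda'$ has determinant at least $Y\det\Lambda$. Then
\[
\sum_{\xi\in\Lambda'\setminus\Lambda}\widehat\Psi(\xi)\ll\frac{X}{Y\det\Lambda}.
\]
\end{lemma}

\begin{proof}
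Let $\pi$ be the orthogonal projection onto $W^\perp$. Then $\pi(\Lambda')$ is a lattice, and
\[
\widehat\Psi(\xi)\ll(1+|\pi\xi|)^{-D-1}(1+|\xi-\pi\xi|)^{-D-1}.
\]
Each fibre of $\pi$ in $\Lambda'$ is a coset of $\Lambda$. By Lemma \ref{lem:count}, the sum of the second factor over a fibre is $\ll1+X/\det\Lambda\le2X/\det\Lambda$, the last inequality being the hypothesis for the sublattice $\{0\}$.

If $M$ is a non-zero sublattice of $\pi(\Lambda')$, then its preimage $\Lambda''$ in $\Lambda'$ satisfies $\det\Lambda''=\det\Lambda\cdot\det M$, so $\det M\ge Y$. By Lemma \ref{lem:count} again, the sum of the first factor over the non-zero points of $\pi(\Lambda')$ is $\ll1/Y$.
\end{proof}

\section{A simultaneous approximation result}\label{sec:simultaneous}

In this section we prove part (1) of Theorem \ref{th:dirichlet}. The argument is a version of Schmidt's lattice method \cite{schmidt}. As in Maynard's work \cite{maynard}, we treat a whole sublattice of large frequencies at once. To avoid losing a power of $r$, we replace the usual induction by a single extremal choice of this sublattice. Put $V=\delta_1\cdots\delta_l$, and write $f_i(x)=\beta_ix+G_i(x)/r$.

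\subsection{Reduction to squarefree moduli}
Write $r=s^2r_0r_1$, where $r_0r_1$ is squarefree, the prime factors of $r_0$ are at most $k$, and those of $r_1$ exceed $k$. Since $x^2$ divides $G_i(x)$, the polynomials $f_i(sr_0x)$ lie in $\F(k,r_1)$. It is enough to solve \eqref{eq:system} for these polynomials with $N/(sr_0)$ in place of $N$, and
\[
\frac{NV}{sr_0\sqrt{r_1}}=\frac{NV}{\sqrt{r_0r}}\ge\frac{NV}{\sqrt{k!\,r}} .
\]
After enlarging $C$, we may therefore assume that $r$ is squarefree and that its prime factors exceed $k$.

\subsection{Poisson summation}
Number the coordinates of $\R^D$ from $0$ to $l$, and let $e_0=(1,0,\dots,0)$. For $n\in\Z$ and $a\in\Z^l$, put
\[
P(n,a)=\Big(\frac nN,\ \frac{f_1(n)-a_1}{\delta_1},\ \dots,\ \frac{f_l(n)-a_l}{\delta_l}\Big).
\]
It suffices to find such a point in the unit ball with $n>0$. The points with $r\mid n$ form a lattice $\Gamma$ of determinant $r/(NV)$, and those with $n$ in any given class modulo $r$ form a coset of $\Gamma$. The dual lattice $\Pi$ of $\Gamma$ consists of the vectors
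\[
\xi(h,m)=\Big(N\Big(\frac hr-\sum_{i=1}^lm_i\beta_i\Big),\ \delta_1m_1,\ \dots,\ \delta_lm_l\Big)\qquad(h\in\Z,\ m\in\Z^l).
\]
For $\xi=\xi(h,m)$ we have
\[
\xi\cdot P(n,a)\equiv\frac{\varphi_\xi(n)}r\pmod1,\qquad\text{where }\varphi_\xi(x)=hx+\sum_{i=1}^lm_iG_i(x).
\]

For $q\mid r$, let $\Pi_q$ be the lattice of those $\xi\in\Pi$ for which $r/q$ divides every coefficient of $\varphi_\xi$. Define
\[
S_q(\xi)=\frac qr\sum_{x=1}^{r/q}e\Big(\frac{\varphi_\xi(qx)}r\Big)\qquad(\xi\in\Pi).
\]
Then $S_q(\xi)=1$ for $\xi\in\Pi_q$. We apply part (2) of Lemma \ref{lem:complete} to the polynomial $\varphi_\xi(qx)/q$ and the modulus $r/q$. It shows that for each $\xi\in\Pi$ there is a divisor $t$ of $r/q$ such that
\begin{equation}\label{eq:weil}
\xi\in\Pi_{qt},\qquad|S_q(\xi)|\le(k-1)^{\omega(t)}t^{-1/2}.
\end{equation}

For $0<\tau\le1$, let $T_\tau$ be the linear map which multiplies coordinate $0$ by $\tau$ and fixes the others. If $\Phi$ is smooth and compactly supported, then Poisson summation over $r/q$ cosets of $T_\tau^{-1}\Gamma$ gives
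\begin{equation}\label{eq:poisson}
\sum_{n\in q\Z}\ \sum_{a\in\Z^l}\Phi\big(T_\tau^{-1}P(n,a)\big)=\frac{\tau NV}q\sum_{\xi\in\Pi}\widehat\Phi(T_\tau\xi)S_q(\xi).
\end{equation}

\subsection{An extremal sublattice}
Let $L\subset\Pi$ be a lattice of rank $j\ge1$, and consider the $j\times j$ minors of a basis matrix of $L$. Let $A(L)$ be the square root of the sum of the squares of the minors which do not involve coordinate $0$. Define $B(L)$ in the same way from the remaining minors. For $L=\{0\}$, put $A(L)=1$ and $B(L)=0$. By the Cauchy--Binet formula,
\begin{equation}\label{eq:binet}
\det(T_\tau L)^2=A(L)^2+\tau^2B(L)^2 .
\end{equation}
Put $\Delta(L)=\max(A(L),B(L))$, so that $\det(T_\tau L)\ge\tau\Delta(L)$. Let $C_0\geq1$ be a large constant depending only on $k$ and $l$, and set
\[
R=C_0k^{\omega(r)},\qquad w_j=R^{2^j-1}.
\]
Thus $w_0=1$ and $w_{j+1}=Rw_j^2$. Among all pairs $(L,q)$ with $q\mid r$ and $L$ a sublattice of $\Pi_q$, choose one which minimizes
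\begin{equation}\label{eq:potential}
\frac{\Delta(L)\sqrt q}{w_j},\qquad j=\operatorname{rank}L .
\end{equation}
The minimum is attained, because the vector of minors of $L$ lies in the discrete set $\bigwedge^j\Pi$. It is at most $1$, which is the value at $(\{0\},1)$. From now on $L$, $q$ and $j$ refer to this choice, and $W$ is the span of $L$.

We claim that $L=\Pi\cap W$. Let $I$ be the index of $L$ in $\Pi\cap W$. If $\xi\in\Pi\cap W$, then $I\xi\in\Pi_q$, and so $\xi\in\Pi_{q'}$ with $q'=q\gcd(I,r/q)\le qI$. Also $\Delta(\Pi\cap W)=\Delta(L)/I$. Passing to the pair $(\Pi\cap W,q')$ therefore multiplies \eqref{eq:potential} by at most $I^{-1/2}$. This forces $I=1$.

\subsection{Completion of the proof}
There are two cases.

\medskip
\noindent\textbf{Case 1:} $A(L)=0$. Then the projection of $W$ onto the last $l$ coordinates is not injective, so $e_0\in W$. Hence $\xi(1,0)=(N/r)e_0$ lies in $L$, and thus in $\Pi_q$. The polynomial attached to this vector is $x$, so $q=r$. Since \eqref{eq:potential} is at most $1$, we get $\det L=\Delta(L)\le w_D/\sqrt r$. By Poisson summation, the non-negativity of $\widehat\Psi$ and Lemma \ref{lem:lower},
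\[
\sum_{\gamma\in\Gamma}\Psi(\gamma)=\frac{NV}r\sum_{\xi\in\Pi}\widehat\Psi(\xi)\gg\frac{NV}{r\det L}\ge\frac{NV}{w_D\sqrt r}\ge\frac{C^{1+\omega(r)}}{(C_0k^{\omega(r)})^{2^D-1}} .
\]
If $C$ is large in terms of $C_0$, $k$ and $l$, then the sum on the left exceeds $\Psi(0)$. So $\Gamma$ contains a non-zero point $P(n,a)$ of length at most $1/4$. Here $n\ne0$, since $|P(0,a)|\ge2$ for $a\ne0$. As $\Gamma=-\Gamma$, we may take $n>0$, and we are done.

\medskip
\noindent\textbf{Case 2:} $A(L)>0$. In particular $j<D$. Put
\[
\tau=A(L)/\Delta(L)\in(0,1],\qquad T=T_\tau,\qquad\Lambda=TL .
\]
Since $\tau B(L)\le A(L)$, formula \eqref{eq:binet} gives
\begin{equation}\label{eq:detL}
\det\Lambda\le\sqrt2\,A(L)=\sqrt2\,\tau\Delta(L).
\end{equation}
The parallelepiped spanned by $e_0$ and a basis of $\Lambda$ has volume $A(L)$. Hence the projection of $e_0$ onto $(TW)^\perp$ has length $A(L)/\det\Lambda\ge1/\sqrt2$. Let $z$ be the vector of length $1/2$ in the direction of this projection. Then $z$ is orthogonal to $\Lambda$, and $z\cdot e_0\ge1/(2\sqrt2)>1/4$.

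Put $\Phi(x)=\Psi(x-z)$. The support of $\Phi$ lies in the unit ball and in the half-space $x\cdot e_0>0$. So if $T^{-1}P(n,a)$ lies in this support, then $0<n\le\tau N\le N$ and $n$ solves \eqref{eq:system}. By \eqref{eq:poisson}, it is now enough to show that
\begin{equation}\label{eq:goal}
\sum_{\xi\in\Pi}\widehat\Psi(T\xi)\,e(-z\cdot T\xi)\,S_q(\xi)\ne0 .
\end{equation}
For $\xi\in L$ the last two factors equal $1$. By Lemma \ref{lem:lower}, these terms contribute
\begin{equation}\label{eq:mainterm}
\sum_{\xi\in L}\widehat\Psi(T\xi)\gg\frac1{\det\Lambda}.
\end{equation}

We turn to the other terms. Let $t$ divide $r/q$, and let $L'\subset\Pi_{qt}$ be a lattice of rank $j'$. The minimality of \eqref{eq:potential}, together with \eqref{eq:detL}, gives
\begin{equation}\label{eq:compare}
\det(TL')\ge\tau\Delta(L')\ge\frac{w_{j'}}{w_j\sqrt t}\,\tau\Delta(L)\ge\frac{w_{j'}}{w_j\sqrt{2t}}\det\Lambda .
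\end{equation}
If $L'\subset L$, we use \eqref{eq:compare} with $t=1$ and $w_{j'}\ge1$. If $L\subsetneq L'\subset\Pi_{qt}$, then $j'\ge j+1$ because $L=\Pi\cap W$. Therefore Lemma \ref{lem:upper} applies to $\Lambda\subset T\Pi_{qt}$ with
\[
X=\sqrt2\,w_j,\qquad Y=\frac{w_{j+1}}{w_j\sqrt{2t}},\qquad\frac XY=\frac{2\sqrt t}R .
\]
In view of \eqref{eq:weil}, the terms of \eqref{eq:goal} with $\xi\notin L$ have total modulus at most
\[
\sum_{t\mid r/q}\frac{(k-1)^{\omega(t)}}{\sqrt t}\sum_{\xi\in\Pi_{qt}\setminus L}\widehat\Psi(T\xi)
\ll\frac1{R\det\Lambda}\sum_{t\mid r}(k-1)^{\omega(t)}=\frac1{C_0\det\Lambda}.
\]
The implied constants here and in \eqref{eq:mainterm} depend only on $l$. Thus \eqref{eq:goal} holds when $C_0$ is large enough. This proves part (1) of Theorem \ref{th:dirichlet}. \qed

\section{The one-dimensional case}\label{sec:1dim}

We first adapt Proposition \ref{prop:gap} to a prescribed length $N$.

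\begin{proposition}\label{prop:length}
Let $k\ge2$, let $r$ and $s$ be positive integers with $r\mid s^{k-1}$, and let $N\ge rs$. Then there is a polynomial $f\in\F(k,r)$ with rational coefficients such that
\[
\|f(n)\|\ge\frac{\sqrt r}{6N}\qquad\text{for all }1\le n\le N .
\]
\end{proposition}

\begin{proof}
Let $d$ be the least multiple of $s$ with $dr\ge2N$. Then $r\mid d^{k-1}$, and $Q=dr$ satisfies $2N\le Q<2N+rs\le3N$. Take $f=f_{1,d,r}$ and apply Proposition \ref{prop:gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Apply Proposition \ref{prop:length} with $s=\lfloor N^{1/k}\rfloor$ and $r=s^{k-1}$. The resulting lower bound is $\gg N^{-(k+1)/(2k)}$, which gives the assertion about $\theta(k,1)$.
\end{proof}

For Theorem \ref{th:generic} we must show that our examples are dense modulo $\Z[x]$. We will identify some of their limit points by means of reciprocity. For a prime $b$ and an integer $u$ not divisible by $b$, put
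\[
v(b,u)=\Big(-\frac{c_j\,u^{k+1-j}}{b^{2j-1}}\Big)_{1\le j\le k}\in\R^k/\Z^k .
\]

\begin{lemma}\label{lem:dense}
The points $v(b,u)$ are dense in $\R^k/\Z^k$.
\end{lemma}

\begin{proof}
Fix a non-zero $m\in\Z^k$, and let $J$ be the largest index with $m_J\ne0$. Then $m\cdot v(b,u)\equiv\varphi(u)/b^{2J-1}\pmod 1$, where
\[
\varphi(x)=-\sum_{j=1}^Jm_jc_j\,b^{2(J-j)}x^{k+1-j}\in x\Z[x].
\]
If $b>|m_J|c_J$, then the coefficient of $x^{k+1-J}$ is not divisible by $b$. By part (1) of Lemma \ref{lem:complete}, the average of $e(\varphi(u)/b^{2J-1})$ over all $u$ modulo $b^{2k-1}$ tends to $0$ as $b\to\infty$. Omitting the multiples of $b$ changes this average by $O(1/b)$. By Weyl's criterion, the points $v(b,u)$ become equidistributed as $b\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:generic}]
Put $\kappa=(k+1)/(2k)\le3/4$. For a positive integer $M$, let $U_M$ be the set of $\alpha\in\R^k/\Z^k$ such that
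\[
\min_{1\le n\le N}\|\alpha_1n+\cdots+\alpha_kn^k\|>\tfrac14N^{-\kappa}
\]
for some integer $N\ge M$. This set is open, and the set in the theorem is the preimage of $\bigcap_MU_M$ in $\R^k$. By Baire's theorem and Lemma \ref{lem:dense}, it suffices to show that each $v(b,u)$ lies in the closure of each $U_M$.

Fix $b$ and $u$. Let $d>b$ be an integer with $du\equiv1\pmod{b^{2k-1}}$, and put $r=d^{k-1}$. Then \eqref{eq:parameters} holds and $Q=d^k$. Let $\alpha(d)\in\R^k/\Z^k$ be the vector of coefficients of $f_{b,d,r}$, and let $N=\lfloor d^k/2\rfloor$. We have $d^k\le5N/2$ and $(5/2)^{3/4}<2$. Hence Proposition \ref{prop:gap} gives
\[
\min_{1\le n\le N}\|f_{b,d,r}(n)\|\ge\tfrac12(d^k)^{-\kappa}>\tfrac14N^{-\kappa}.
\]
So $\alpha(d)\in U_M$ when $d$ is large.

For $1\le j\le k$, the integer $(b\bar b)^{2j-1}+(du)^{k+1-j}$ is congruent to $1$ modulo each of the coprime numbers $d^{k+1-j}$ and $b^{2j-1}$. Dividing by their product, we find from \eqref{eq:def} that
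\[
\alpha_j(d)\equiv\frac{c_j\,\bar b^{\,2j-1}}{d^{k+1-j}}\equiv-\frac{c_j\,u^{k+1-j}}{b^{2j-1}}+\frac{c_j}{b^{2j-1}d^{k+1-j}}\pmod1 .
\]
Thus $\alpha(d)\to v(b,u)$ as $d\to\infty$ in its residue class.
\end{proof}

\section{The general case}\label{sec:general}

We pass from one polynomial to $l$ polynomials by the standard device of splitting one fine inequality into $l$ coarse ones.

\begin{proof}[Proof of part (2) of Theorem \ref{th:dirichlet}]
Let $f$ be given by Proposition \ref{prop:length}. Put $M_i=\lfloor1/(2\delta_i)\rfloor$, so that $1/4\le M_i\delta_i\le1/2$. Define $f_1=f$ and $f_{i+1}=M_if_i$ for $1\le i<l$. All these polynomials lie in $\F(k,r)$.

Suppose that $n$ solves \eqref{eq:system}. For $i<l$ we have $M_i\|f_i(n)\|\le1/2$, and hence $\|f_{i+1}(n)\|=M_i\|f_i(n)\|$. Therefore
\[
\|f(n)\|=\frac{\|f_l(n)\|}{M_1\cdots M_{l-1}}\le4^{l-1}\delta_1\cdots\delta_l\le\frac{\sqrt r}{8N}.
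\]
This contradicts the choice of $f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exact}]
Take all the $\delta_i$ equal in part (1) of Theorem \ref{th:dirichlet}, and recall that $C^{\omega(r)}\ll r^\epsilon$. For $f_1,\dots,f_l\in\F(k,r)$ and $N\geq1$ we obtain
\[
\min_{1\le n\le N}\ \max_{1\le i\le l}\|f_i(n)\|\ll\big(r^{1/2+\epsilon}/N\big)^{1/l}.
\]
(If the required value of $\delta_i$ exceeds $1/2$, this bound is trivial.) Hence $\theta_\sigma(k,l)\ge(2-\sigma)/(2l)$ for all $0\le\sigma\le1$.

Now let $\sigma\le1-1/k$. Put $s=\lfloor N^{\sigma/(k-1)}\rfloor$ and $r=s^{k-1}$. Then $N^\sigma\ll r\le N^\sigma$ and $rs\le N$. Part (2) of Theorem \ref{th:dirichlet} provides $f_1,\dots,f_l\in\F(k,r)$ such that
\begin{equation}\label{eq:final}
\min_{1\le n\le N}\ \max_{1\le i\le l}\|f_i(n)\|>\big(2^{-2l-1}\sqrt r/N\big)^{1/l}\gg N^{-(2-\sigma)/(2l)} .
\end{equation}
This gives the reverse inequality. Finally, $\theta_1(k,l)\le\theta_{1-1/k}(k,l)=(k+1)/(2kl)$.
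\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:primes}]
The bound for $\theta(k,l)$ follows from \eqref{eq:final} with $\sigma=1-1/k$. For the same polynomials, let $a_{ij}$ be the coefficient of $x^j$ in $f_i$. Then $\sum_ja_{ij}h_j(p)=f_i(p-1)$, and $1\le p-1\le N$ for every prime $p\le N$. So \eqref{eq:final} gives the second assertion as well.
\end{proof}

\end{document}
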